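\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[Cantor Branch Sets in Dimension 3]{The Existence of Branched Coverings with Cantor Branch Set in Dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a discrete open mapping of the $3$-sphere onto itself, of degree $7$, whose branch set is a Cantor set. This disproves the Church--Hemmingsen conjecture. More generally, every closed oriented $3$-manifold has a discrete open mapping onto the sphere that branches exactly on a Cantor set. Hence every cocompact torsion-free Kleinian group has an automorphic discrete open mapping with totally disconnected branch set. The proof starts from a covering of Alexander type and cuts its branch graph into pieces that are small both in the range and in the domain.
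\end{abstract}
\maketitle

\section{Introduction}

A continuous mapping $f$ between oriented $n$-manifolds is a \emph{branched covering} if it is discrete, open and sense-preserving. Its \emph{branch set} $B_f$ consists of the points at which it is not a local homeomorphism. By Reshetnyak's theorem, every non-constant quasimeromorphic mapping is a branched covering (see \cite{ri}). We consider the question whether, for $n=3$, a non-empty branch set has to be one-dimensional. Our main result shows that it does not.

\begin{thm}\label{main}
Let $M$ be a closed connected oriented $3$-manifold. Then there is a branched covering $F:M\to\Sph^3$ such that $B_F$ and $F(B_F)$ are Cantor sets. The local degree of $F$ is $7$ at every point of $B_F$. If $M=\Sph^3$, then $F$ can be chosen of degree $7$.
\end{thm}

\begin{cor}\label{klein}
Let $G$ be a cocompact Kleinian group of orientation-preserving isometries of $\mathbb{H}^3$. Then there is a $G$-automorphic branched covering $\mathbb{H}^3\to\Sph^3$ whose branch set is the union of the elliptic axes of $G$ and a closed totally disconnected set. In particular, if $G$ is torsion-free, the branch set is totally disconnected.
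\end{cor}

Automorphic quasimeromorphic mappings were constructed by Martio and Srebro \cite{ms} for groups of finite covolume, by Tukia \cite{tu} for torsion-free groups, and by Saucan \cite{sa} for groups with torsion of bounded order. Peltonen \cite{pe} constructed quasimeromorphic mappings on Riemannian manifolds. All these results rest on Alexander's construction \cite{al}, and in dimension $3$ the mappings branch along a graph.

For an arbitrary branched covering, \v{C}ernavski\u{\i} \cite{ce} and V\"ais\"al\"a \cite{va} proved that $\dim B_f\le n-2$. For $n\ge5$, iterated suspensions of the universal covering of the Poincar\'e sphere have $\dim B_f=n-4$. The assertion that for $n=3$ a non-empty branch set has dimension $1$ goes back to \cite{ch} and is known as the Church--Hemmingsen conjecture; see \cite{he} and \cite{ap}. In its support, Martio and Rickman \cite{mr} showed that a non-empty branch set in dimension $3$ has positive length. Aaltonen and Pankka \cite{ap} showed that a counterexample must have perfect local monodromy, and they proved the conjecture for local multiplicity at most three. In the opposite direction, the closest result known to us is that of Heinonen and Rickman \cite{hr}, who constructed quasiregular self-mappings of $\Sph^3$ whose branch set \emph{contains} a wild Cantor set.

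Theorem \ref{main} is topological, as is the conjecture. The mapping $F$ is a uniform limit of piecewise linear (PL), hence quasimeromorphic, branched coverings, and it is PL off $B_F$. We do not claim that $F$ itself is quasimeromorphic.

We shall work with the following class of coverings.

\begin{defn}
Let $\Omega\subset\Sph^3$ be open and connected, and let $W$ be an open subset of a closed oriented PL $3$-manifold $M$. A proper PL branched covering $f:W\to\Omega$ of degree $7$ is \emph{admissible} if $\Gamma=f(B_f)$ is a non-empty finite graph, every point of $\Gamma$ has valence $2$, $3$ or $6$, and the monodromy around every edge is a $3$-cycle. We call $\Gamma$ the \emph{branch graph}.
\end{defn}

Theorem \ref{main} follows from a local statement.

\begin{thm}\label{local}
Let $f:W\to\Omega$ be admissible, and suppose that its monodromy group contains $A_7$. Then there are a Cantor set $K\subset\Omega$ and a proper branched covering $F:W\to\Omega$, equal to $f$ outside a compact set, such that $F$ is an unbranched $7$-fold covering over $\Omega\setminus K$, each point of $K$ has exactly one preimage, and $B_F=F^{-1}(K)$.
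\end{thm}

The idea of the proof is as follows. With the help of two extra sheets, an edge with $3$-cycle monodromy can be cut into two linked parts without changing the covering manifold. Repeated cuts make the pieces of $\Gamma$ small in the range. The main difficulty is to make their preimages small while keeping all seven sheets joined near every piece, so that the process can continue. A cut leaves two sheets unused, and in these sheets the place where the two parts link can be moved freely. This allows us to adapt the argument by which Bing \cite{bi} proved that the double of the solid horned sphere is $\Sph^3$.

Section 2 contains the background on monodromy and the form of Alexander's trick that we need. In Section 3 we show how to cut the branch graph. Section 4 carries out the shrinking and proves Theorem \ref{local}. In Section 5 we deduce Theorem \ref{main} and Corollary \ref{klein}.

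\section{Preliminaries}

Until we pass to the limit, all mappings, graphs, balls and surfaces are PL, and all graphs are finite. We use regular neighbourhoods and general position as in \cite{rs}. In particular, arcs in a $3$-manifold can be perturbed to be embedded and, apart from their endpoints, disjoint from a given graph.

\subsection{Monodromy}
A PL branched covering is determined, up to a homeomorphism of its domain, by its monodromy \cite{fo}. We use two standard facts. The fundamental group of the complement of a graph in a ball is generated by meridians, and a transitive permutation group generated by $3$-cycles is the alternating group.

Let $f$ be admissible. Over a small ball around $y\in\Gamma$, the mapping $f$ is a disjoint union of cones on branched coverings $\Sph^2\to\Sph^2$. By the Riemann--Hurwitz formula, a cone of degree $k$ is ramified over exactly $k-1$ of the edges at $y$. Also $k\ne2$, and each edge is ramified in exactly one cone. So there are three kinds of points of $\Gamma$:
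\begin{itemize}
\item \emph{edge points}, of valence $2$, with local degrees $3,1,1,1,1$;
\item \emph{tripods}, of valence $3$, with local degrees $4,1,1,1$;
\item \emph{hubs}, of valence $6$, with a single preimage.
\end{itemize}
An arc of $\Gamma$ whose interior consists of edge points has five \emph{lifts}: one is ramified and four are unramified.

\begin{defn}
An open set $U\subset\Omega$ is \emph{full} if it is connected and the monodromy group of $f$ over $U\setminus\Gamma$ contains $A_7$. A graph in $\Omega$ is \emph{full} if it is connected and all its connected open neighbourhoods are full.
\end{defn}

A hub is a full graph, and so is every connected graph that contains a full graph. Every full open set contains a full graph disjoint from $\Gamma$, namely a bouquet of loops whose monodromies generate $A_7$. The preimage of a full graph is connected, since the preimages of its regular neighbourhoods are connected.

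Let $b\notin\Gamma$, and call the points of $f^{-1}(b)$ \emph{sheets}. Let $\alpha$ be an arc from $b$ to an edge point or tripod $y$, otherwise disjoint from $\Gamma$. The \emph{block} of $\alpha$ is the set of sheets from which $\alpha$ lifts to an arc ending at the ramified point over $y$. It has three or four elements, respectively.

\begin{lem}\label{block}
If $U$ is full and $b,y\in U$, then every set of sheets of the appropriate size is the block of some arc from $b$ to $y$ in $U$.
\end{lem}

\begin{proof}
The group $A_7$ is transitive on subsets of a given size. Precede any arc from $b$ to $y$ by a loop in $U\setminus\Gamma$ with suitable monodromy, and use general position.
\end{proof}

\subsection{Alexander's Trick}
Alexander's construction replaces a ball in the range by its exterior. We apply this to thin lenses placed along a surface.

Let $Z$ be $\Sph^3$ or a $3$-ball, and let $\Sigma\subset Z$ be a properly embedded compact orientable surface. Let a graph, whose vertices off $\partial\Sigma$ are trivalent, divide $\Sigma$ into faces $\Delta_1,\dots,\Delta_r$. We assume that each face is an embedded compact surface and that each edge separates two different faces. Take copies $Z_0,\dots,Z_r$ of $Z$. Cut $Z_0$ along $\Sigma$ and $Z_i$ along $\Delta_i$, and glue each side of $\Delta_i$ in $Z_0$ to the opposite side of $\Delta_i$ in $Z_i$. This gives a branched covering $\widetilde Z\to Z$ of degree $r+1$, branched over the given graph. Crossing $\Delta_i$ permutes the sheets by $(0\,i)$. Hence the monodromy around an edge between $\Delta_i$ and $\Delta_j$ is a $3$-cycle on $\{0,i,j\}$.

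\begin{lem}\label{alex}
\textup{(a)} If $Z$ is a ball and each face is a disc meeting $\partial Z$ in one arc, then $\widetilde Z$ is a ball.

\textup{(b)} Let $Z=\Sph^3$, and let each face be a disc or an annulus with unknotted core. Then $\widetilde Z$ is obtained from $\Sph^3$ by surgery on the cores of the annuli. An annulus that gives its core the framing $k$ produces the surgery coefficient $2k$.
\end{lem}

\begin{proof}
Thicken each $\Delta_i$ to a lens $L_i$, that is, to $\Delta_i\times[-1,1]$ with the fibres over the graph collapsed. The lenses have disjoint interiors. The space $\widetilde Z$ is obtained from $Z$ by replacing each $L_i$ with a copy of $\overline{Z\setminus L_i}$, glued by the map that exchanges the two sides of the lens.

In case (a), both $L_i$ and $\overline{Z\setminus L_i}$ are balls, attached along a disc in their boundaries. For a disc in case (b), both are balls attached along their whole boundaries. These replacements do not change the manifold.

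For an annulus, both are solid tori. Let $\mu,\ell$ be the meridian and the Seifert longitude of $L_i$. The gluing map fixes $\ell+k\mu$ and reverses $\mu$. It therefore sends $\ell$, which bounds a disc in $\overline{Z\setminus L_i}$, to $\ell+2k\mu$.
\end{proof}

\subsection{Modifications}
An admissible covering $g:W\to\Omega$ is a \emph{modification of $f$ over} an open set $U$ if, for some compact $E\subset U$, we have $g^{-1}(E)=f^{-1}(E)$ and $g=f$ outside this set. Then $g^{-1}(U)=f^{-1}(U)$. A finite succession of modifications over $U$ is again one. We usually keep the letters $f$ and $\Gamma$ for the modified covering and its branch graph.

We use two kinds of modifications. The first replaces $f$ by $f\circ h^{-1}$, where $h$ is a compactly supported orientation-preserving homeomorphism of $W$. This moves all preimages by $h$ and changes neither $\Gamma$ nor the monodromy.

The second is \emph{replacement over a ball}. Let $Q\subset\Omega$ be a ball with boundary transverse to $\Gamma$, such that $f^{-1}(Q)$ is a disjoint union of balls. Let $g:Q'\to Q$ be another branched covering by a disjoint union of balls, isomorphic to $f$ over $\partial Q$. The isomorphism extends by coning to a homeomorphism $f^{-1}(Q)\to Q'$. We may thus replace $f$ over $Q$ by $g$, without changing $W$.

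\section{Cutting the Branch Graph}

The constructions of this section take place in thin regular neighbourhoods of trees supplied by Lemma \ref{block}. By general position, they can be kept off the parts of $\Gamma$ that are not being changed, and off any prescribed graph that misses the part being changed. We always keep them off a full bouquet in the set $U$ in which we work. Thus $U$ remains full.

\subsection{Creating Hubs}

\begin{lem}\label{hub}
Let $U$ be full.

\textup{(a)} Any two tripods in $U$ can be merged into one hub by a modification over $U$ that creates no other vertices.

\textup{(b)} Let $a\subset U$ be an oriented arc of edge points, and let $p$ be an interior point of $a$. There is a modification over $U$ that makes $p$ a hub. It keeps the part of $a$ after $p$, and it replaces the part before $p$ by an arc with the same endpoints together with two loops at $p$.
\end{lem}

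\begin{proof}
Fix $b\in U\setminus\Gamma$ and number the sheets $0,\dots,6$. In case (a), join $b$ to the two tripods by arcs with blocks $\{0,1,2,3\}$ and $\{3,4,5,6\}$. In case (b), join $b$ to $p$ and to two interior points of $a$ preceding $p$ by arcs with blocks $\{0,1,2\}$, $\{0,3,4\}$ and $\{0,5,6\}$.

In both cases the arcs form a tree. Its preimage consists of seven copies of the tree, made connected by six identifications of points, and so is again a tree. Hence a regular neighbourhood $Q$ of the tree has a ball as preimage. Replace $f$ over $Q$ by the cone on its boundary values. In case (b), choose the cone structure of $Q$ so that the vertex is $p$ and the part of $a\cap Q$ after $p$ is a ray.
\end{proof}

\subsection{Two Moves}
Call an arc $\alpha$ a \emph{connector} if it joins two edge points, is otherwise disjoint from $\Gamma$, and the blocks of its two halves have exactly one sheet in common. Let $Q$ be a regular neighbourhood of a connector. Then $\Gamma\cap Q$ is a trivial tangle with two strands. After renumbering the sheets, its two standard meridians act as
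\[ x=(0\,1\,2),\qquad y=(2\,3\,4). \]
The preimage of $\alpha$ is a forest, and $f^{-1}(Q)$ consists of three balls, of degrees $5,1,1$. The following moves change $f$ only on the ball of degree $5$. The first is the analogue for $3$-cycles of the Montesinos move for transpositions (see \cite{pi}).

\begin{lem}[The switch]\label{switch}
A replacement over $Q$ turns the two strands into two disjoint arcs that join the ends of the first strand to the ends of the second, in whichever of the two possible ways is prescribed.
\end{lem}

\begin{proof}
Write $Q=D^2\times[0,1]$ with both strands vertical. Either end of each strand can be chosen as its upper end, since one strand can be rotated about $\alpha$. Over $Q$ the covering has the form $\varphi\times\mathrm{id}$, where $\varphi:D'\to D^2$ and $D'$ is a union of three discs.

We have $xy=(0\,1\,2\,3\,4)$ and $(xy)^2x(xy)^{-2}=y$, that is,
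\begin{equation}\label{five} xyxyx=yxyxy. \end{equation}
Let $\tau$ be the half twist of $D^2$ that exchanges the two branch values. It acts on the monodromy by $(x,y)\mapsto(xyx^{-1},x)$, and \eqref{five} says that $\tau^5$ fixes $(x,y)$. Thus $\tau^5\varphi=\varphi\widetilde\tau$ for a homeomorphism $\widetilde\tau$ of $D'$ that is the identity on $\partial D'$.

Let $\tau_t$ be an isotopy of $D^2$, fixed on the boundary, from the identity to $\tau^5$. The covering $(u,t)\mapsto(\tau_t\varphi(u),t)$ has domain $D'\times[0,1]$, a union of balls, and is isomorphic to $\varphi\times\mathrm{id}$ over $\partial Q$. It is branched over a braid with five half twists. This braid joins the lower end of each old strand to the upper end of the other.
\end{proof}

\begin{lem}[The square]\label{square}
A replacement over $Q$ turns the two strands into a circle carrying four tripods, each joined by an edge to one of the four points of $\Gamma\cap\partial Q$.
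\end{lem}

\begin{proof}
Take two parallel properly embedded discs in a ball. Divide the first by a diameter into faces $\Delta_1,\Delta_2$, and the second into faces $\Delta_3,\Delta_4$. The covering of Section 2.2 is branched over a trivial tangle, with $3$-cycles on $\{0,1,2\}$ and $\{0,3,4\}$. It is therefore a model for the part of $f$ of degree $5$ over $Q$.

Join the centres of the two discs by a straight tube. We obtain an annulus with the same two boundary circles. Divide it along its core, and join each of the four ends of the old diameters to the core by an arc. Choose the four arcs disjoint. This gives four discs, which meet $\partial Q$ in the same four arcs as the old faces; number them accordingly. The associated covering is the same as before over $\partial Q$, and its domain is a ball by Lemma \ref{alex}(a).
\end{proof}

\subsection{Cutting an Edge}

\begin{lem}\label{cut}
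Let $U$ be full, let $a\subset U$ be an oriented arc of edge points, and let $S$ be a set of two unramified lifts of $a$. There is a modification over $U$ that replaces $a$ by two disjoint connected graphs $a^-$ and $a^+$. The graph $a^-$ contains the initial point of $a$. The graph $a^+$ consists of a tripod $v$, a loop at $v$, and an arc, called the stem, from $v$ to the terminal point of $a$.

Moreover, there is a ball $R\subset U$, with boundary transverse to the new branch graph, such that:
\begin{enumerate}
\item[(i)] $R$ meets the new branch graph in the loop, an initial segment of the stem, and two disjoint arcs of edge points of $a^-$;
\item[(ii)] the preimage of $R$ has three components, of degrees $5,1,1$. The two lifts of the stem that end at the terminal points of the lifts in $S$ begin in the components of degree $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose interior points $q_2,q_1,p$ of $a$, in this order. By Lemma \ref{block} there is a connector from $p$ to $q_1$ whose block at $q_1$ consists of one of the three sheets ramified at $p$ and the two unramified sheets that do not belong to $S$. Apply Lemma \ref{square} to it. Let $v$ be the tripod now joined to the terminal point of $a$, and call the joining edge the stem. Let $e',e''$ be the other two edges at $v$. The move does not affect the sheets of $S$, so the corresponding lifts of the stem begin at unramified points over $v$.

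Take a small ball $R_0$ around $v$ and a point $b\in\partial R_0\setminus\Gamma$. Join $b$ to the three points of $\Gamma\cap\partial R_0$ by arcs in $\partial R_0$ that meet only at $b$. The three resulting meridians have product $1$ and act transitively on four sheets. Any two of them generate the same group as all three, so their blocks are distinct. Number the sheets so that the blocks at $e'$ and $e''$ are
\[ \{0,1,3\}\quad\text{and}\quad\{0,2,3\}, \]
and so that $5,6$ correspond to $S$. The set $U\setminus R_0$ is full. Hence there is an arc $\beta$ from $b$ to $q_2$, meeting $R_0$ only at $b$, with block $\{1,2,4\}$.

Let $R$ be a regular neighbourhood of $R_0\cup\beta$. It meets $\Gamma$ in a star at $v$ and in one strand $s$ through $q_2$. The monodromy over $R$ has the orbits $\{0,1,2,3,4\}$, $\{5\}$, $\{6\}$. This gives (ii), which is not affected by further modifications inside $R$.

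The set $\{1,2,4\}$ meets each of $\{0,1,3\}$ and $\{0,2,3\}$ in one sheet. So, following the chosen arcs to $b$ and then $\beta$, and perturbing, we obtain disjoint connectors in $\inter R$ from $e'$ and from $e''$ to two points of $s$. Let $s_0$ be the segment of $s$ between these two points. Apply Lemma \ref{switch} to both connectors, so as to join $s_0$ to the parts of $e'$ and $e''$ that contain $v$. This creates a loop at $v$. The two outer parts of $s$ become joined to the outer parts of $e'$ and $e''$, and they form the two arcs in (i).

Finally, the other three tripods of the square still lie on a path, and everything that has replaced $a$, except for $a^+$, is connected to this path. This is the graph $a^-$.
\end{proof}

\section{Shrinking the Branch Graph}

Throughout this section $f:W\to\Omega$ is admissible and $\Omega$ is full. We fix metrics on $\Sph^3$ and $M$.

\subsection{Preliminaries}

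\begin{defn}
A \emph{configuration} for $f$ consists of finitely many disjoint full graphs, called \emph{clusters}, and finitely many disjoint arcs of edge points, called \emph{bridges}, which together cover $\Gamma$. Each cluster is required to meet $\Gamma$, and each bridge meets the union of the clusters exactly in its two endpoints.
\end{defn}

A cluster may contain arcs that do not lie in $\Gamma$. To \emph{attach} a graph to a cluster \emph{inside} a connected open set means to add it to the cluster, together with arcs in that set that join its components to the cluster. These arcs are chosen otherwise disjoint from $\Gamma$ and from all clusters. When we work on a bridge, we keep the constructions of Section 3 off all clusters and all other bridges.

Our aim is to reach a configuration with small clusters and no bridges.

\subsubsection{The initial configuration}\label{initial}
The number of tripods is even, since they are the vertices of odd valence. Merge them in pairs by Lemma \ref{hub}(a), and put a hub on each circle component of $\Gamma$ by Lemma \ref{hub}(b). Take small closed stars of the hubs in $\Gamma$ as clusters, and the remaining parts of the edges as bridges.

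\subsubsection{Advancing along a bridge}\label{advance}
Let $e$ be a bridge that starts on the cluster $C$. Let $p$ be an interior point of $e$, and let $U$ be a full set containing the segment of $e$ up to $p$. We create a new cluster near $p$ in two stages.

(A) Make $p$ a hub by applying Lemma \ref{hub}(b) in $U$ to a short arc around $p$. Let $e_1$ be the part of $e$ from $p$ onwards.

(B) Let $V\subset U$ be any connected open neighbourhood of $p$. It is full. On each of the five half-edges at $p$ other than $e_1$, choose a short arc close to $p$ but not containing it. Orient the arc away from $p$, and cut it by Lemma \ref{cut} in $V$. The five graphs $a^-$, the segments joining them to $p$, and a short initial segment of $e_1$ form a full graph $C'\subset V$. It is joined to the rest of $\Gamma$ only by the remaining part $e'$ of $e_1$. Everything else that came from the segment of $e$ before $p$ lies in $U$, and we attach it to $C$ inside $U$.

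In the new configuration, $C$ has been enlarged within $U$, there is a new cluster $C'\subset V$, and $e$ has been replaced by the bridge $e'$, which starts on $C'$.

\subsection{Shrinking in the Range}

\begin{prop}\label{range}
For every $\varepsilon>0$ there is a modification of $f$ with a configuration that has no bridges and whose clusters have diameter less than $\varepsilon$.
\end{prop}

\begin{proof}
Let $\delta=\varepsilon/10$, and take an initial configuration with stars of diameter less than $\delta$. Divide each bridge into at least two arcs of diameter less than $\delta$, and advance to the division points in turn. At each step let $U$ be a connected neighbourhood of the arc from the preceding hub to the division point $p$, lying within distance $\delta$ of that arc. It is full because it contains a hub. Let $V$ lie within distance $\delta$ of $p$. At the end, merge the last piece of each bridge with the two clusters at its ends. Each resulting cluster lies within distance $3\delta$ of one hub.
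\end{proof}

\subsection{Shrinking in the Domain}
Let $X,Y$ be disjoint surfaces without boundary in $W$, closed as subsets of $W$. We call them \emph{walls}. A subset of $\Omega$ is \emph{$X$-free} if its preimage misses $X$, \emph{$Y$-free} if its preimage misses $Y$, and \emph{free} if it is both. Since $f$ is proper, a compact set with one of these properties has a neighbourhood with the same property. A modification over an open set does not change these properties of that set.

\begin{prop}\label{domain}
There is a modification of $f$ with a configuration that has no bridges and in which each cluster is $X$-free or $Y$-free.
\end{prop}

By small homeomorphisms of $W$, we keep the lifts of bridges transverse to the walls and their endpoints off the walls. The \emph{word} of an oriented lift is the sequence of letters $X,Y$ that records its crossings. A \emph{run} is a maximal string of equal consecutive letters, and $\overline w$ denotes the word $w$ read backwards.

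\subsubsection{Moving the lifts}
We need two ways of changing words. The first also holds with $X$ and $Y$ exchanged.

\begin{lem}\label{slide}
Let $e$ be a bridge that starts on a $Y$-free cluster $C$. Let $\lambda$ be a lift of $e$, and let $\sigma$ be a non-degenerate proper initial segment of $\lambda$ that misses $Y$ and ends off the walls. Then we can advance along $e$ in such a way that:
\begin{enumerate}
\item[(i)] the enlarged cluster $C$ is $Y$-free, and the new cluster $C'$ is free;
\item[(ii)] the lift of the new bridge that corresponds to $\lambda$ has the word of $\lambda\setminus\sigma$;
\item[(iii)] the words of the other lifts change only by letters $X$ at the beginning.
\end{enumerate}
The other clusters and bridges, and their preimages, are unchanged. If $C$ is free and $\sigma$ misses both walls, then the enlarged cluster $C$ can be kept free.
\end{lem}

\begin{proof}
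Let $U$ be a connected $Y$-free neighbourhood of $C$. Carry out stage (A) at a point $p$ very close to the start of $e$. Let $\widetilde p$ be the preimage of the new hub, and let $\lambda_1$ be the lift of $e_1$ that ends as $\lambda$ did. The segment $\sigma_1$ of $\lambda_1$ from $\widetilde p$ to the endpoint of $\sigma$ lies in $f^{-1}(U)\cup\sigma$, so it misses $Y$.

Slide $\widetilde p$ along $\sigma_1$ by a homeomorphism $h$ supported in a thin neighbourhood of $\sigma_1$, so that $h(\lambda_1)$ is the closure of $\lambda_1\setminus\sigma_1$. We choose the support disjoint from $Y$ and from the preimages of all clusters and all other bridges. It meets the other lifts of $e_1$ only near $\widetilde p$. Replace $f$ by $f\circ h^{-1}$. Since $h$ is the identity near $Y$, the set $U$ remains $Y$-free, and the moved parts of the other lifts miss $Y$.

The point $p$ is now free. Carry out stage (B) in a free neighbourhood $V$ of $p$. This gives (i)--(iii). For the last assertion, choose $U$ free and the support of $h$ disjoint from both walls.
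\end{proof}

For the second lemma, suppose that a subarc of a bridge has been cut by Lemma \ref{cut} in a free set $U$. Let $e^+$ be an arc of $\Gamma$ that starts at $v$, follows the stem, and continues along the old bridge. Let $R^-$ be the ball obtained from $R$ by removing a thin boundary collar in which $\Gamma$ is a product.

\begin{lem}\label{push}
Let $\lambda$ be a lift of $e^+$ that begins in a component $\widetilde R$ of degree $1$ of $f^{-1}(R)$ and ends off the walls. Write its word as $w_1w_2$. There is a homeomorphism $h$, supported in the union of $\widetilde R$ and an arbitrarily thin tube around a proper initial segment of $\lambda$, such that for $f\circ h^{-1}$:
\begin{enumerate}
\item[(i)] the lift $h(\lambda)$ misses both walls;
\item[(ii)] for each of the two arcs of $a^-\cap R$, the lift that lay in $\widetilde R$ has the word $w_1\overline{w_1}$;
\item[(iii)] the lift of the loop that lay in $\widetilde R$ has the word $\overline{w_2}w_2$;
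\item[(iv)] if $w_2$ is empty, the lift of $R^-$ that lay in $\widetilde R$ misses both walls.
\end{enumerate}
The rest of $f^{-1}(\Gamma)$ is not moved.
\end{lem}

\begin{proof}
Identify the union of $\widetilde R$ and the tube with a cylinder $D^2\times[0,2]$ in the following way. The ball $\widetilde R$ is $D^2\times[0,1]$, and the lift $\widetilde R^-$ of $R^-$ is a smaller coaxial cylinder inside it. The lift $\lambda$ leaves $\widetilde R^-$ upwards along the axis. The four ends of the two lifted arcs run vertically from the bottom of $\widetilde R^-$ to $D^2\times\{0\}$. The walls meet the cylinder in horizontal discs at heights between $1$ and $2$, one for each letter of $w_1w_2$.

Move and flatten $\widetilde R^-$ vertically, by a homeomorphism fixed on the boundary of the cylinder, until it lies above the discs of $w_1$ and below those of $w_2$. The four vertical ends are stretched across the discs of $w_1$. This gives (ii) and (iv), and the word of $\lambda$ becomes $w_2$.

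Next, slide the lift of $v$ along the rest of $\lambda$ past the discs of $w_2$, within a thinner tube that misses the two arcs. This drags both ends of the lifted loop across these discs, and gives (i) and (iii).
\end{proof}

\subsubsection{Proof of Proposition \ref{domain}}
Start with the configuration of Section \ref{initial}. After a small homeomorphism of $W$ the hubs are free, so we may assume that all clusters are free. We simplify the bridges in three steps.

\medskip
\noindent\emph{Step 1. We may assume that every cluster is $X$-free or $Y$-free, that the end clusters of every bridge are free, and that the ramified lift of every bridge misses both walls.}

Consider a bridge, and apply Lemma \ref{slide} repeatedly to its ramified lift. The first time, take $\sigma$ disjoint from both walls, so that the old cluster stays free. Each later time, take $\sigma$ with exactly one crossing. The cluster from which we advance is then $Y$-free or $X$-free, according as this crossing is with $X$ or with $Y$, and it no longer meets any bridge. The new cluster is free, and the word of the ramified lift has lost one letter. We stop when this word is empty.

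\medskip
\noindent\emph{Step 2. We may assume, in addition, that at most one lift of each bridge meets the walls.}

Let $e$ be a bridge, and divide its four unramified lifts into two pairs $S_1,S_2$. Let $U_1,U_2$ be connected free neighbourhoods of its end clusters, equal if the clusters coincide and disjoint otherwise. Near each end of $e$ choose a short arc $a_i\subset U_i$, oriented towards the middle of $e$. Cut it by Lemma \ref{cut} with $S=S_i$. We can take the two balls $R_1,R_2$ disjoint, because $U_2\setminus R_1$ is full.

The middle of $e$ now lies in a component $D$ of $\Gamma$ that consists of two loops joined by an edge $e^+$. The lifts of $e^+$ have the same words as those of $e$, since $U_1$ and $U_2$ are free. Attach the end segment of $e$ and the graph $a_i^-\setminus\inter R_i$ to the corresponding end cluster inside $U_i\setminus(R_1\cup R_2)$. Declare the two arcs of $a_i^-\cap R_i$ to be bridges.

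For $i=1,2$, apply Lemma \ref{push} at $R_i$ to both lifts in $S_i$, with $w_2$ empty. All crossings lie outside $f^{-1}(U_1\cup U_2)$, so the tubes need not reach the preimage of the opposite ball, and the four supports can be taken disjoint. The end clusters remain free. All five lifts of $e^+$ now miss the walls, and by (iv) the set
\[ R_1^-\cup e^+\cup R_2^- \]
is free.

Let $U'$ be a connected free neighbourhood of this set. Identify the sheets along a path parallel to $e^+$. The monodromy over $R_i^-$ is the alternating group on the five sheets not in $S_i$. These two groups generate $A_7$, so $U'$ is full. Adding a full bouquet in $U'$ to $D$, with a connecting arc and off the other clusters, we make $D$ into a free cluster.

We have replaced $e$ by four bridges that satisfy the conditions of Step 1. For each of them, only the two lifts in the components of degree $1$ over $R_i$ can meet the walls. Apply the same construction to each of these four bridges, now putting these two lifts in different pairs. Each resulting bridge has at most one lift that meets the walls.

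\medskip
\noindent\emph{Step 3. Removing the bridges.}

This step follows the idea of Bing \cite{bi}. Label every cluster by a wall that its preimage misses, using the label $Y$ for all clusters that are free at this point. Call a bridge a \emph{$Y$-bridge of weight $m$} if:
\begin{itemize}
\item both its end clusters have the label $Y$;
\item all its lifts miss $Y$, except possibly one unramified lift;
\item the word of that lift has exactly $m$ runs of the letter $Y$.
\end{itemize}
Define $X$-bridges by exchanging the letters. By Step 2, every bridge is at first a $Y$-bridge.

A $Y$-bridge of weight $0$ is $Y$-free. We merge it with its end clusters into one cluster with the label $Y$.

Let $e$ be a $Y$-bridge of weight $m\ge1$, with exceptional lift $\lambda$. Apply Lemma \ref{slide}, with $\sigma$ ending just before the first crossing with $Y$. The old clusters keep their labels. The new bridge $e'$ starts on a free cluster $C'$, to which we give the label $X$. All lifts of $e'$ miss $Y$, except the one corresponding to $\lambda$. The word of that lift consists of $2m-1$ alternating runs, the first and last being runs of $Y$, possibly followed by one more run of $X$. Write it as $w_1w_2$, where $w_1$ consists of the first $m$ runs.

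Let $U$ be a connected free neighbourhood of $C'$. Cut a short arc $a\subset U$ near the start of $e'$ by Lemma \ref{cut}, choosing $S$ to contain the exceptional lift. Attach the initial segment of $e'$ and the graph $a^-\setminus\inter R$ to $C'$ inside $U\setminus R$. Let $e^+$ be the arc from $v$ to the terminal point of $e'$. Apply Lemma \ref{push} to its exceptional lift, with the decomposition $w_1w_2$. The cluster $C'$ remains free. There are two things left to account for.

First, the two arcs of $a^-\cap R$ have both ends on $C'$. For each of them, one unramified lift has the word $w_1\overline{w_1}$, and the other lifts miss both walls. This word has $2m-1$ runs, and it begins and ends with $Y$. So it has $m-1$ runs of $X$, and the two arcs are $X$-bridges of weight $m-1$.

Second, $e^+$ is now $Y$-free. Add it, with a small star of $v$, to the cluster at its terminal point, which has the label $Y$. What remains of the loop at $v$ is a bridge with both ends on this cluster. One unramified lift of it has the word $\overline{w_2}w_2$, and the other lifts miss both walls. If $m=1$, this word contains no $Y$. If $m\ge2$, then after deleting a possible run of $X$ at each end it has $2m-3$ runs, and it begins and ends with $Y$. In both cases we have a $Y$-bridge of weight $m-1$.

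Thus a bridge of weight $m\ge1$ has been replaced by three bridges of weight $m-1$, and all other bridges keep their types and weights. The same argument applies to $X$-bridges. The sum of the numbers $4^m$ over all bridges decreases at each operation. After finitely many operations no bridge remains, and the preimage of every cluster misses the wall by which it is labelled. \qed

\subsection{Passing to the Limit}
Suppose that a configuration has no bridges. Choose disjoint compact regular neighbourhoods of its clusters. Over the interior of each of them, $f$ is again admissible, and this interior is full. So Propositions \ref{range} and \ref{domain} can be applied there.

\begin{lem}\label{small}
For every $\varepsilon>0$ there is a modification $g$ of $f$ with a configuration that has no bridges and in which every cluster $C$ satisfies
\[ \operatorname{diam}C<\varepsilon,\qquad \operatorname{diam}g^{-1}(C)<\varepsilon. \]
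\end{lem}

\begin{proof}
Cover $M$ by the interiors of finitely many balls $B_j$, each contained in the interior of a ball $B_j'$ of diameter less than $\varepsilon$. A connected set of diameter at least $\varepsilon$ meets both $\partial B_j$ and $\partial B_j'$ for some $j$.

Apply Proposition \ref{range}. Then, for each $j$ in turn, apply Proposition \ref{domain} over neighbourhoods of the current clusters. As walls take the intersections of $\partial B_j$ and $\partial B_j'$ with the preimages of these neighbourhoods. Choose the neighbourhoods so thin that they satisfy the diameter bound and all the disjointness conditions already obtained. These conditions then pass to the new clusters. At the end, no cluster has a preimage that meets both spheres of a pair. Since the preimage of a cluster is connected, its diameter is less than $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
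Iterating Lemma \ref{small}, we obtain admissible coverings $f_k$ and non-empty compact sets $N_k\subset\Omega$, $k\ge1$, where $f_1$ is a modification of $f$ and:
\begin{enumerate}
\item[(a)] $N_k$ has finitely many components, its interior contains the branch graph of $f_k$, and $N_{k+1}\subset\inter N_k$;
\item[(b)] for each component $N$ of $N_k$, both $N$ and $f_k^{-1}(N)$ have diameter less than $1/k$;
\item[(c)] for $l\ge k$, we have $f_l=f_k$ outside $f_k^{-1}(N_k)$, and $f_l^{-1}(N)=f_k^{-1}(N)$ for each component $N$ of $N_k$.
\end{enumerate}
By (b) and (c), the $f_k$ converge uniformly to a continuous mapping $F$. It equals $f$ outside a compact set, and so it is proper. Put
\[ K=\bigcap_k N_k,\qquad \widetilde K=\bigcap_k f_k^{-1}(N_k). \]
The set $K$ is compact, non-empty and totally disconnected.

The mapping $F$ sends $f_k^{-1}(N)$ into $N$ for each component $N$ of $N_k$, and it equals $f_k$ elsewhere. Hence $F^{-1}(K)=\widetilde K$, and $F:W\setminus\widetilde K\to\Omega\setminus K$ is a sense-preserving unbranched $7$-fold covering. For $y\in K$, the set $F^{-1}(y)$ is the nested intersection of the compact sets $f_k^{-1}(N)$, where $N$ is the component of $N_k$ containing $y$. By (b), it is a single point $x$. So $F$ is surjective and discrete, and it maps $\widetilde K$ homeomorphically onto $K$.

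Let $O$ be an open neighbourhood of such a point $x$. Since $F$ is proper,
\[ O'=\Omega\setminus F(W\setminus O) \]
is an open neighbourhood of $y$ with $F^{-1}(O')\subset O$. Thus $F(O)\supset O'$, which shows that $F$ is open. Moreover, every point of $O'\setminus K$ has seven preimages in $O$. So the local degree of $F$ at $x$ is $7$, and $B_F=\widetilde K$.

It remains to exclude isolated points. Suppose that a ball $B$ around $y$ meets $K$ only at $y$. Since $B\setminus\{y\}$ is simply connected, its preimage has seven components, and each of them accumulates at $x$. But this preimage contains a connected punctured neighbourhood of $x$, a contradiction. Hence $K$ is a Cantor set.
\end{proof}

\section{Closed Manifolds and Kleinian Groups}

\begin{proof}[Proof of Theorem \ref{main}]
First let $M=\Sph^3$. Apply the construction of Section 2.2 to the six faces of a cube in $\Sph^3$. By Lemma \ref{alex}(b), we get a covering $\Sph^3\to\Sph^3$ of degree $7$, branched over the edges of the cube. It is admissible. Its monodromy group is transitive and generated by $3$-cycles, so it is $A_7$. Theorem \ref{local}, with $\Omega=W=\Sph^3$, gives the required mapping.

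A general $M$ is obtained by surgery on a link in $\Sph^3$ all of whose framings are even \cite{ka}. We may assume that all components are unknotted. Indeed, to change a self-crossing of a component, add a split Hopf link with framings $(0,0)$, and slide one strand of the crossing over each of its two components, so as to create a clasp of the appropriate sign. This preserves $M$, the evenness of the framings, and the knot types of the other components. The two added components are unknotted.

So let the components be unknots $\gamma_1,\dots,\gamma_r$ with framings $2k_1,\dots,2k_r$, and let $\Omega_1,\dots,\Omega_r$ be disjoint open tubular neighbourhoods of them. Let $T_i\subset\Omega_i$ be the boundary of a thinner tube. On $T_i$ take an annulus whose core runs once along the longitude and $k_i$ times along the meridian. This core is isotopic to $\gamma_i$ in $\Omega_i$, and the annulus gives it the framing $k_i$. Divide the complementary annulus of $T_i$ into five discs by five spanning arcs.

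Apply Section 2.2 to the $6r$ faces of $\Sigma=T_1\cup\dots\cup T_r$. By Lemma \ref{alex}(b), we obtain a branched covering $f:M\to\Sph^3$ of degree $6r+1$. Over $\Omega_i$, the sheet $0$ and the six sheets attached along $T_i$ form one component $W_i$ of $f^{-1}(\Omega_i)$, and all other components are mapped homeomorphically. The covering $W_i\to\Omega_i$ is admissible, and its meridians generate $A_7$. Replace it, for each $i$, by the mapping of Theorem \ref{local}. The branch set of the resulting mapping $F$, and its image, are finite disjoint unions of Cantor sets, hence Cantor sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{klein}]
The quotient of $\Sph^2$ by a finite rotation group is a sphere. Hence $M=\mathbb{H}^3/G$ is a closed oriented $3$-manifold, and the projection $\pi:\mathbb{H}^3\to M$ is a branched covering whose branch set is the union of the elliptic axes. Take $F$ from Theorem \ref{main}. Then $F\circ\pi$ is $G$-automorphic, and its branch set is $B_\pi\cup\pi^{-1}(B_F)$. The set $\pi^{-1}(B_F)$ is closed, and it is totally disconnected because $\pi$ is discrete.
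\end{proof}

\begin{rem}
For $M=\Sph^3$, the proof gives a Cantor set in $\Sph^3$ whose complement has a connected $7$-fold covering space that is again the complement of a Cantor set in $\Sph^3$. In particular, $F(B_F)$ is wild.
\end{rem}

\begin{rem}
Step 3 of Section 4.3 gives no uniform bound for the dilatations of the mappings $f_k$. We leave open whether the branch set of a quasimeromorphic mapping in dimension $3$ can be a Cantor set.
\end{rem}

\end{document}
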